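\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\title{Lc-trivial fibrations and the period of the Albanese torsor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fo}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
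\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $(X,\Delta)\to Z$ be an lc-trivial fibration. We show that $n(K_X+\Delta)$ comes from a Cartier divisor on a resolution of $Z$ for $n=Na$. Here $a$ is the period of the Albanese torsor of the generic fiber, and $N$ depends only on $\dim X$ and the Cartier index of $K_X+\Delta$. No polarization of the fibers is needed, and the linear dependence on $a$ is optimal. If the general fiber has irregularity zero, then $a=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are complex unless another field is named.

For an lc-trivial fibration $\pi\colon (X,\Delta)\to Z$, the canonical bundle formula expresses $K_X+\Delta$ as the pullback of $K_Z+\bB_Z+\bM_Z$. The passage from $X$ to $Z$ can create denominators: a fiber of multiplicity $r$ in a minimal elliptic surface contributes $1-\frac1r$. Hashizume \cite[Theorem 1.1]{H} bounded these denominators in terms of $\dim X$, the Cartier index of $K_X+\Delta$ on a resolution, and a number $v$. This $v$ is the fiber volume of an effective Weil divisor on $X$ which is ample on the general fiber and contains none of its lc centers.

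We remove the polarization and determine what has to replace it. Let $a(\pi)$ be the period of the Albanese torsor of a smooth projective model of the generic fiber (Definition \ref{def-index}). It divides the degree of every rational multisection of $\pi$. It equals $1$ if a resolution of the general fiber has irregularity zero.

\begin{thm}[Main result]\label{main}
Given $d,m\in\Z_{>0}$, there is $N=N(d,m)\in\Z_{>0}$ with the following property. Let $\pi\colon(X,\Delta)\to Z$ be an lc-trivial fibration from a projective lc pair, and assume that
\begin{itemize}
\item $\dim X=d$, and
\item the pullback of $m(K_X+\Delta)$ to some resolution of $X$ is Cartier.
\end{itemize}
Put $n=N\cdot a(\pi)$. Then the moduli part can be chosen so that
\begin{itemize}
\item $n(K_X+\Delta)\sim n\pi^*(K_Z+\bB_Z+\bM_Z)$,
\item $n\bM$ is b-Cartier, and
\item the pullback of $n(K_Z+\bB_Z+\bM_Z)$ to any resolution of $Z$ is Cartier.
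\end{itemize}
If $Z$ underlies a klt pair, then $n(K_Z+\bB_Z+\bM_Z)$ is itself Cartier.
\end{thm}

Under the hypotheses of \cite[Theorem 1.1]{H} we have $a(\pi)\le C(d,m)\,v$ (Proposition \ref{polarized}). So Theorem \ref{main} contains that theorem, with a bound linear in $v$. Example \ref{sharp} shows that the factor $a(\pi)$ is necessary. It also shows that a bound in terms of $d$ and $m$ alone fails for \emph{every} smooth fiber with trivial canonical bundle and positive irregularity.

The first two conclusions are known. Birkar \cite[Lemma 7.4]{B2} proved them for polarized fibers, and OpenAI \cite{O1,O2} and Hu--Liu--Shen \cite{HLS} removed the polarization. Those results control $\bM$ but not the denominators of $\bB$. The third conclusion is the contribution of this paper. It has the following consequence, which improves \cite[Theorem 1.2]{H}.

\begin{thm}\label{bpf}
Given $d,m\in\Z_{>0}$, there is $N=N(d,m)\in\Z_{>0}$ with the following property. Let $(X,\Delta)$ be a projective klt pair of dimension $d$ with $m(K_X+\Delta)$ Cartier. Suppose that $e(K_X+\Delta)$ is semi-ample, where $e=\pm1$, and let $\pi$ be the associated contraction. Then $|Na(\pi)\,e(K_X+\Delta)|$ is base point free and defines $\pi$.
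\end{thm}

Both theorems rest on a bound for multiple fibers over a curve. Let $\K$ be the fraction field of the henselization of $\C[t]_{(t)}$.

\begin{thm}\label{local}
Let $X$ be a smooth projective variety over $\K$ such that $X_{\overline{\K}}$ is birational to an lc log Calabi--Yau pair. Let $a$ be the period of its Albanese torsor. Then the gcd of the multiplicities of the special fiber of a regular projective model of $X$ divides $Na$, where $N$ depends only on $\dim X$.
\end{thm}

This gcd divides $\chi(\cO_X)$ by Esnault--Levine--Wittenberg \cite{ELW}. For restrictions on multiple fibers when the total space is itself Calabi--Yau, see Kim--Oguiso--Shinder \cite{KOS}. The essential case of Theorem \ref{local} is that of a Calabi--Yau variety of odd dimension, where $\chi(\cO_X)=0$ and no bounded polarization is known to exist.

Section \ref{sec3} reduces the three theorems to this case. Section \ref{sec4} proves an auxiliary bound on torsion in $H_1$. It adapts the method of diagonal products from \cite{O1}, and we claim no novelty for it. Section \ref{sec5} is the main part. If the dual complex of the degeneration is not of maximal dimension, we use a positivity argument on the Albanese varieties of the minimal strata. If it is of maximal dimension, we apply Section \ref{sec4} to the Gross--Siebert mirror \cite{GS1,GS2}.

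The constant $N$ is not explicit. The proof uses several recent preprints, and the statements taken from them are listed in Section \ref{sec2}.

\section{Definitions}\label{sec2}

For b-divisors, lc-trivial fibrations and the canonical bundle formula we follow \cite[Section 2]{H}. A quantity is \emph{bounded} if it has an upper bound depending only on the dimension. A variety is \emph{of Calabi--Yau type} if it is birational to a projective $Y$ carrying an lc pair with $K_Y+\Delta_Y\sim_\Q0$. The irregularity $q$ and the Albanese variety are those of a smooth projective model. Resolving klt singularities does not change $\pi_1$ \cite{T}, and we use this without comment.

\begin{defn}[Index and period]\label{def-index}
Let $X$ be a geometrically integral variety over a field of characteristic zero. Its \emph{index} $\ind X$ is the gcd of the degrees of its smooth closed points. A smooth projective model of $X$ has a universal morphism to a torsor $\Alb^1X$ under an abelian variety. Zero-cycles of degree $e$ map to the $e$-th multiple $\Alb^eX$ of this torsor. The \emph{period} is the order of $\Alb^1X$, so it divides $\ind X$.
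\end{defn}

The index can be computed on any dense open subset. Hence $\ind S$ divides $\ind X$ if $X$ dominates $S$. Over $\K$, the index is the gcd that appears in Theorem \ref{local} \cite{GLL}. The finite extensions of $\K$ are the fields $\K_r=\K(t^{1/r})\cong\K$, and $\overline\K\cong\C$ as abstract fields. Every variety over $\K$ is defined over the function field of a complex curve.

\begin{defn}[Model]\label{def-model}
Let $X$ be an $n$-dimensional variety over the fraction field of the local ring $\cO$ of a smooth complex curve, with parameter $t$. A \emph{model} is a flat projective $\cO$-scheme $\cX$ with generic fiber birational to $X$, such that $(\cX,D)$ is $\Q$-factorial dlt and $K_\cX+D\sim0$. Here $X_0=\sum a_fD_f$ is the special fiber and $D=\sum D_f$.

The lc centers of $(\cX,D)$ are called \emph{strata}. For a stratum $V$, let $\partial V$ be the union of the smaller strata in $V$. Then $(V,\partial V)$ is dlt and $K_V+\partial V\sim0$. All minimal strata have the same dimension $w$ \cite[Theorem 4.40]{K}. The dual complex $\Sigma$ of $D$ has dimension $k=n-w$. We view its points as monomial valuations $v$ with $v(t)=1$.

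A \emph{subdivision} is a model $\cX'\to\cX$ which, over the snc locus, is a sequence of blow-ups of strata. Any such sequence extends to a model, by resolving and running an MMP over $\cX$. Finitely many rational piecewise linear functions on $\Sigma$ become linear on the simplices of a suitable subdivision.
\end{defn}

We will use the following results.

\begin{enumerate}
\renewcommand{\labelenumi}{(K\arabic{enumi})}
\item Pseudo-effective projective lc pairs have good minimal models (OpenAI and Hu--Ji--Liu; see \cite[Section 1]{HLS}). Together with \cite{Z}, this shows that the base of the MRC fibration of a variety of Calabi--Yau type has a terminal model with $K\sim_\Q0$.

\item A projective klt variety $W$ with $K_W\sim_\Q0$ has a quasi-\'etale Galois cover $A\times Y$, where $A$ is abelian and $Y=\prod Y_i$. Each $Y_i$ is canonical, is an irreducible Calabi--Yau or symplectic variety, and has simply connected smooth locus \cite{HP,FGSW}. Every rational image of $Y_i$ of smaller dimension is rationally connected (Lazi\'c--Peternell; see \cite[Proposition 4.2]{HLS}).

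\item The index of a projective lc log Calabi--Yau pair is bounded in terms of its dimension and a common denominator of its coefficients. If $Y$ is projective and canonical with $K_Y\sim0$, then automorphisms act on $H^0(K_Y)$ with bounded order. If an lc-trivial fibration satisfies $K_X+\Delta+\frac1m\operatorname{div}\psi=\pi^*D_Z$, then the moduli part defined by $D_Z$ has b-Cartier index bounded in terms of $m$ and $\dim X$ \cite[Corollary 1.5, Theorem 1.6]{HLS}.

\item Let $X\to S$ be a contraction of projective varieties with $X$ canonical, $K_X\sim0$ and $0<\dim S<\dim X$. If a resolution of $S$ is rationally connected, then $S$ is isomorphic in codimension one to a normal projective variety of bounded degree \cite[Theorem 1.7(ii)]{HLS}.

\item For an ample divisor $H$ on an $n$-dimensional $X$, let $\epsilon(H)$ be the Seshadri constant at a very general point. Let $\gamma(H)$ be the supremum of the multiplicities at that point of effective $\Q$-divisors $\Q$-linearly equivalent to $H$. Then $\epsilon(H)\le(H^n)^{1/n}\le\gamma(H)$. Suppose that $X$ is canonical, $K_X\sim_\Q0$, and $\gamma(H)/\epsilon(H)$ exceeds a constant $C_n$. Then $X$ has a rational fibration, with base of dimension strictly between $0$ and $n$, whose very general fiber is not of general type. It can be chosen equivariant for a finite group preserving $H$ \cite[Lemma 3.2]{HLS}.

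\item On a traceless abelian variety over the function field of a complex curve, the order of a rational torsion point is bounded in terms of the dimension and the gonality of the curve \cite[Theorem 1.1]{LY}.

\item Let $S\to C$ be a contraction from a normal projective $\Q$-Gorenstein variety to a smooth curve, with klt general fiber. Then $-K_{S/C}$ is not nef and big \cite[Theorem 5.1]{AD}.
\end{enumerate}

In (K2), the projections $Y\to Y_i$ are unique up to order, since their relative tangent sheaves are the maximal proper kernels of nonzero reflexive forms. The Galois group acts separately on $A$ and $Y$. The subgroup acting on $A$ by translations has bounded index, by Minkowski's bound for finite subgroups of $\mathrm{GL}_{2\dim A}(\Z)$. The quotient by this subgroup is a cover
\begin{equation}\label{W1}
W_1\longrightarrow W
\end{equation}
of bounded degree, defined by a characteristic subgroup of $\pi_1(W_{\rm reg})$. The Albanese map of $W_1$ is a fiber bundle with fiber $Y/\Gamma$, where $\Gamma$ is the subgroup acting trivially on $A$.

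\section{Proofs of main results}\label{sec3}

In this section we deduce the results of the introduction from the next theorem, which is proved in Section \ref{sec5}.

\begin{thm}\label{CY}
Let $X$ be a projective canonical variety over $\K$ of dimension $n\ge3$, with $K_X\sim0$ and $H^i(X,\cO_X)=0$ for $0<i<n$. Then $\ind X$ is bounded.
\end{thm}

\begin{lem}\label{torsor}
A torsor of order $a$ under an abelian variety $A$ over $\K$ has a point over $\K_{ca}$ for a bounded $c$.
\end{lem}

\begin{proof}
After adjoining the $3$-torsion of $A$, the monodromy $T$ is unipotent. We have $H^1(\K,A)=A_{\rm tors}/(T-1)$. The operator $S=1+T+\dots+T^{a-1}$ is surjective on $A_{\rm tors}$, so $H^1(\K_a,A)$ is the same quotient. Restriction is induced by $S$, so it is multiplication by $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
\setcounter{step}{0}
Note that $\ind X$ divides $r\cdot\ind X_{\K_r}$, so bounded field extensions are harmless.

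\begin{step}
We remove the rationally connected part. Smooth projective rationally connected varieties over the fields $\K_r$ have rational points \cite{GHSt}. Hence $X$ and the base of its MRC fibration have the same index. They also have the same Albanese torsor. By (K1) we may replace $X$ with a terminal $W$ satisfying $K_W\sim_\Q0$. By Lemma \ref{torsor}, it suffices to bound $\ind W$ when $\Alb^1W$ has a point.
\end{step}

\begin{step}
We remove the abelian factor. The surjection $\pi_1^{\rm et}(W_{\rm reg})\to\mathrm{Gal}(\overline\K/\K)=\widehat\Z$ splits. So every characteristic finite quasi-\'etale cover of $W_{\overline\K}$ descends to $\K$. This applies to the cover (\ref{W1}), of degree $e$ say.

Pulling back points gives a morphism $\Alb^1W\to\Alb^eW_1$. Hence the period of $W_1$ divides $e$, and $\Alb^1W_1$ has a point after a bounded extension. The fiber over this point is a form of $Y/\Gamma$. Its universal quasi-\'etale cover descends to a form $Y_\K$ of $Y$, and $\ind W$ divides $\ind Y_\K$.
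\end{step}

\begin{step}
We treat the remaining factors. After a bounded extension, the Galois group preserves each projection $Y\to Y_i$. Then $Y_\K$ is a product of forms of the $Y_i$, and its index divides the product of their indices. If $\dim Y_i$ is even, the index divides $\chi(\cO_{Y_i})$ by \cite{ELW}, and this is $2$ or $1+\frac12\dim Y_i$. If $\dim Y_i$ is odd, Theorem \ref{CY} applies.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The divisor $m\Delta$ is integral. By (K3) there is a multiple $m'$ of $m$, depending only on $d$ and $m$, such that $m'(K_X+\Delta)$ is principal on the generic fiber. A vertical $\Q$-divisor which is $\Q$-linearly trivial over $Z$ is a pullback. So we can write
\[
K_X+\Delta+\tfrac1{m'}\operatorname{div}\psi=\pi^*D_Z,\qquad D_Z=K_Z+\bB_Z+\bM_Z .
\]
Together with (K3), this gives the first two conclusions.

Let $\phi\colon Z'\to Z$ be a resolution, and let $\pi'\colon X'\to Z'$ be induced by a sufficiently high resolution of $X$. Then $m'\pi'^*\phi^*D_Z$ is integral. Let $P$ be a prime divisor on $Z'$, with coefficient $c$ in $\phi^*D_Z$. Let $\iota$ be the gcd of the multiplicities of the components of $\pi'^*P$ that dominate $P$. Then $m'\iota c\in\Z$.

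Restrict $\pi'$ to a general complete intersection curve in $Z'$, and localize at a point of $P$. We obtain a regular model over $\K$ with the same $\iota$, and the period of its generic fiber divides $a(\pi)$. By Theorem \ref{local}, $\iota$ divides a bounded multiple of $a(\pi)$. This proves the third conclusion.

Finally, a $\Q$-Cartier divisor on a klt pair is Cartier if its pullback to a resolution is Cartier \cite[Lemma 3.1]{H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bpf}]
By \cite[Theorem 4.1]{A} there is a klt pair $(Z,B)$ with $K_Z+B\sim_\Q D_Z$. For $n$ as in Theorem \ref{main}, the divisor $H=enD_Z$ is ample and Cartier, and $2H-(K_Z+B)$ is ample. As in the proof of \cite[Theorem 1.2]{H}, Koll\'ar's effective base point free theorem and Fujino's very ampleness lemma show that a bounded multiple of $H$ is very ample.
\end{proof}

\begin{prop}\label{polarized}
In Theorem \ref{main}, let $F$ be the general fiber. Let $A\ge0$ be a Weil divisor on $X$ which is $\Q$-Cartier and ample over a dense open subset of $Z$. Assume that $(F,\Delta|_F+tA|_F)$ is lc for some $t>0$. Then $a(\pi)\le C(d,m)\operatorname{vol}(A|_F)$.
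\end{prop}

\begin{proof}
We follow an argument of \cite{B3}. Take a $\Q$-factorial dlt modification $F'$ of $(F,\Delta|_F)$. Let $F''\to F'$ extract the divisors whose log discrepancy for $(F',0)$ is less than $\frac1m$. Log discrepancies of $(F,\Delta|_F)$ lie in $\frac1m\Z$, so these divisors are lc places. Thus $F''$ is $\frac1m$-lc, the pullback of $A|_F$ is integral, nef and big, and $-K_{F''}$ is pseudo-effective.

By \cite[Theorem 1.1]{B3}, $|bA|$ is birational on the generic fiber for some $b=b(d,m)$. A general linear section of the image gives a zero-cycle of positive degree at most $b^d\operatorname{vol}(A|_F)$.
\end{proof}

\begin{exam}\label{sharp}
Let $F$ be smooth and projective with $K_F\sim0$ and $q(F)>0$. For $a$ prime to the degree of the isogeny $\Aut^0F\to\Alb F$, a subgroup $\mu_a\subset\Aut^0F$ acts freely. Let $\mu_a$ also act faithfully, with a fixed point, on a curve $C$ of genus at least two. Consider
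\[
\pi\colon X=(F\times C)/\mu_a\longrightarrow C/\mu_a .
\]
Then $X$ is smooth, $\pi$ is its Iitaka fibration, and $a(\pi)$ divides $a$. The restriction of $K_X$ to the reduced fiber $F/\mu_a$ has order $a$. So the integer $n$ in Theorem \ref{main} must be divisible by $a$.
\end{exam}

\section{Torsion in the first homology group}\label{sec4}

The next proof uses the diagonal quotient of \cite{O1}, together with a Wronskian.

\begin{lem}\label{primitive}
Let $X$ be projective, $\Q$-factorial and terminal of dimension $n\geq2$, with $K_X\sim0$. Suppose that every divisor on $X$ of positive Iitaka dimension is big. If $Y\to X$ is a connected cyclic \'etale cover of degree $r$ with $q(Y)=0$, then $r$ is bounded.
\end{lem}

\begin{proof}
\setcounter{step}{0}
By Miyaoka's generic semipositivity, we can choose a very ample $H$ such that $\Omega_X$ is semistable of degree zero on a general curve $C\subset X_{\rm reg}$ cut out by $|H|$. Put $Z=(Y\times Y)/\mu_r$, for the diagonal action. Let $L$ be the pullback of $H\boxtimes H$ under the \'etale map $Z\to X\times X$.

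\begin{step}
We show that $\gamma(H)/\epsilon(H)$ and $\gamma(L)/\epsilon(L)$ are bounded.

Given a rational fibration on a terminal variety with $K\sim0$, let $M$ be the strict transform of a general very ample divisor on the base. Suppose that $M$ is $\Q$-Cartier and big. On the general fiber of a resolved fibration, the pullback of $M$ is supported on exceptional divisors, so it is at most a multiple of the canonical divisor. Hence that fiber is of general type.

On $X$, the divisor $M$ is big by hypothesis. On $Z$, consider a fibration equivariant for the exchange of the factors, and choose the class of $M$ to be invariant. Since $q(Y)=0$, the pullback of $M$ to $Y\times Y$ is $M_1\boxtimes M_1$, for a $\mu_r$-invariant class $M_1$ with $h^0(M_1)\ge2$. Then $rM_1$ comes from $X$, so it is $\Q$-Cartier and big, and so is $M$. Now apply (K5).
\end{step}

\begin{step}
We bound $\epsilon(L)$. Let $T<\epsilon(L)$ be a positive rational number with $T^n\ge2\cdot6^n(2n)!\,H^n$. For large and divisible $a$, the divisor $aL$ separates $k$-jets at a general point, where $k=Ta$. Choose a space of sections of dimension $J=\binom{k+2n}{2n}$ which does so. As $K_Z\sim0$, its Wronskian $\omega$ is a nonzero section of $JaL$.

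The diagonal of $X\times X$ lifts to $r$ disjoint copies of $X$ in $Z$. Vanishing to order $2k$ along one of them imposes at most $\sum_{i<2k}h^0(X_{\rm reg},S^i\Omega_X(2aH))$ conditions. Filter these spaces by the order of vanishing along $C$, whose conormal bundle is $\cO_C(-H)^{n-1}$. A semistable bundle of slope $\mu$ on $C$ has no sections if $\mu<0$, and has $h^0\le(\mu+1)\cdot\mathrm{rank}$ otherwise. So the sum is at most
\[
(2k)^n(2a+1)^{n-1}(2aH^n+1)\le(6ka)^nH^n\le J/2 .
\]
Thus $\omega$ vanishes to order at least $kJ/2$ along each copy.

Restrict $\omega$ to the fiber $Y$ of the first projection over a very general $x\in X$, and take the norm along the second projection. This gives a nonzero section of $rJaH$ of order at least $rkJ/2$ at $x$. Hence $T\le2\gamma(H)$.

By Step 1, it follows that $\epsilon(L)/(H^n)^{1/n}$ is bounded, and then so is $\gamma(L)/(H^n)^{1/n}$. But $\gamma(L)^{2n}\ge L^{2n}\ge r(H^n)^2$.\qedhere
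\end{step}
\end{proof}

\begin{prop}\label{torsion}
If $X$ is smooth, projective and of Calabi--Yau type, then the torsion subgroup of $H_1(X,\Z)$ has bounded exponent.
\end{prop}

\begin{proof}
\setcounter{step}{0}
We use induction on the dimension.

\begin{step}
We reduce to cyclic quotients of one factor in (K2). The MRC fibration preserves $\pi_1$, so by (K1) we may replace $X$ with a terminal $W$ satisfying $K_W\sim_\Q0$. By the transfer map on resolutions, it suffices to treat the cover $W_1$ of (\ref{W1}).

The torsion of $H_1(W_1,\Z)$ is the image of $\Gamma$, and elements with a fixed point on $Y$ map to zero. So we must show that if $g\in\Gamma$ has prime power order, then a bounded power of $g$ has a fixed point. By (K3) we may assume that $g$ preserves each $Y_i$ and its volume form, and we may treat the factors separately. Let $\Gamma_0\subset\langle g\rangle$ be the largest subgroup with a fixed point on $Y_i$. We must bound the degree of the cyclic \'etale cover $Y_i/\Gamma_0\to Y_i/\langle g\rangle$.

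Let $X$ now denote a $\Q$-factorial terminalization of $Y_i/\langle g\rangle$, and let $\chi$ be a character of $\pi_1(X)$ defining the cover. If Lemma \ref{primitive} does not apply, then (K1) gives a contraction $X\to S$ with $0<\dim S<\dim X$, after we replace $X$ with a crepant canonical model. By (K2) and (K4), $S$ is isomorphic in codimension one to a variety $\widehat S$ of bounded degree.
\end{step}

\begin{step}
We bound $\chi$ on the fibers. A resolution of $X$ is smooth over an open set $S^\circ\subset\widehat S_{\rm reg}$, with fiber $G$. By induction, a bounded multiple of $\chi$ defines a torsion section of the relative $\Pic^0$. A general curve section of $\widehat S$ has bounded gonality, and its part in $S^\circ$ carries all of $\pi_1(S^\circ)$. Since $q(X)=0$, the monodromy has no invariants in $H^1(G,\Q)$. By (K6), a bounded multiple of $\chi$ is trivial on $G$. It therefore comes from a character $\chi_S$ of $\pi_1(S^\circ)$.
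\end{step}

\begin{step}
We bound $\chi_S$. Suppose it has order $e$ around a prime divisor $P$. Then $e$ divides all multiplicities over $P$, so the discriminant coefficient of $P$ lies in $[1-\frac1e,1)$. By (K3) with $m=1$ and $D_Z=0$, this coefficient has bounded denominator. So $e$ is bounded, and a bounded multiple of $\chi_S$ is a character of $H_1(\widehat S_{\rm reg},\Z)$. This group is finite because $q(\widehat S)=0$. There are finitely many possibilities for it because $\widehat S$ has bounded degree.\qedhere
\end{step}
\end{proof}

\section{Lc-trivial fibration with Calabi--Yau fiber}\label{sec5}

In this section we prove Theorem \ref{CY}. Let $X$ be as in that theorem, and define it over a curve.

A relative dlt minimal model has $K_\cX+D\sim\lambda X_0$ for some $\lambda\in\Q$. The discriminant coefficient is $1$, so $\lambda$ has bounded denominator by (K3). After a bounded extension of $\K$ we have $\lambda\in\Z$, and then $X$ has a model in the sense of Definition \ref{def-model}. We assume this from now on.

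\subsection{Models}

\begin{lem}\label{cohom}
Let $\cX$ be a model, not necessarily $\Q$-factorial.
\begin{enumerate}
\item $H^i(\Sigma,\Q)=0$ for $0<i<n$. If $k=n$, then $H^n(\Sigma,\Q)\ne0$.
\item Suppose that a holomorphic $1$-form is given on $\Alb V$ for every stratum $V$ of dimension $w$ or $w+1$, compatibly with pullback. Then the forms on the minimal strata are zero.
\end{enumerate}
\end{lem}

\begin{proof}
As $\cX$ has rational singularities and the base is a curve, the higher direct images of $\cO_\cX$ are locally free by Koll\'ar's theorem. So $H^i(X_0,\cO_{X_0})$ and its quotient $\mathrm{Gr}_F^0H^i(D,\C)$ vanish for $0<i<n$.

Apply $\mathrm{Gr}_F^0$ to the Mayer--Vietoris spectral sequence of $D$. The strata have rational singularities, so we get
\[
E_1^{p,q}=\bigoplus_{\dim V=n-p}H^q(V,\cO_V).
\]
This term has pure weight $q$. Hence the sequence degenerates at $E_2$, and $E_2^{p,q}=0$ for $0<p+q<n$.

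The iterated residues of a generator of $K_\cX+D$ define a nonzero functional $\mathrm{tr}$ on $E_1^{k,w}$. It kills the image of $d_1$ by the residue theorem. Since $E_2^{p,0}=H^p(\Sigma,\C)$, we get (1).

In (2) we may assume $w>0$. The conjugate forms give a class $\alpha\in E_1^{k,1}$. By compatibility, $\beta\mapsto\mathrm{tr}(\alpha\cup\beta)$ kills the image of $d_1$ in $E_1^{k,w-1}$, and this image is the whole space. By Serre duality, $\alpha=0$.
\end{proof}

For a section $\theta$ of a Cartier divisor on $\cX$, the function $v\mapsto v(\theta)$ is concave and piecewise linear on each simplex of $\Sigma$. For a module $\fa$ of sections, put $v(\fa)=\min_{\theta\in\fa}v(\theta)$.

\begin{lem}\label{flop}
Let $L$ be very ample on a model $\cX$, and let $\fa\subset H^0(\cX,L)$ be a submodule of full rank. Let $\cX'$ be a subdivision on whose simplices $v(\fa)$ is linear, and let $L'$ be the moving part of $\fa$ on $\cX'$. Then there are flops $\cX'\dashrightarrow\cX^+$ to a model on which the transform $L^+$ of $L'$ is semi-ample. They are isomorphisms outside the base locus of the moving part, and they preserve the dual complex.
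\end{lem}

\begin{proof}
By linearity, the base locus contains no stratum. For a general member $\Theta$ of the moving part, run a $(K_{\cX'}+D+\varepsilon\Theta)$-MMP with scaling. It ends with a good minimal model by \cite{BCHM}, since subtracting a small multiple of $X_0$ makes the pair klt. Every contracted curve lies in the base locus.
\end{proof}

\begin{lem}\label{onecenter}
There is a model $\cX$ with a semi-ample $\Q$-divisor $L$, defining a contraction $\phi$, such that $\phi$ maps all minimal strata birationally onto one variety $\overline W$. Any two minimal strata are joined by a chain of $(w+1)$-dimensional strata with image $\overline W$. Every stratum of the latter kind is generically a $\mathbb P^1$-bundle over $\overline W$, whose boundary consists of two sections.
\end{lem}

\begin{proof}
Start with any model, a very ample $L$ and a minimal stratum $W$. Put $\fa_1=H^0(\cX,L)$. Call a submodule \emph{admissible} if it has the same restriction to $W$ as $\fa_1$, and it has the form
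\[
\{\theta\in\fa_1\mid v(\theta)\ge\psi(v)\text{ for all }v\in\Sigma\}
\]
for some function $\psi$.

By Chevalley's lemma, there is $c$ such that the elements of $\fa_1\setminus t\fa_1$ have multiplicity at most $c$ along every minimal stratum. Such elements satisfy $v(\theta)\le c$ on $\Sigma$. Hence every admissible module contains $t^c\fa_1$, and there is a minimal admissible module $\fa$.

Apply Lemma \ref{flop} to $\fa$, and let $\phi\colon\cX^+\to\overline\cX$ be the ample model of $L^+$. The image $\overline L$ of $L^+$ is an ample Weil divisor with $H^0(\overline\cX,\overline L)=\fa$, and a general section vanishes on no lc center. Since $\fa|_W$ is very ample, $\phi$ is birational on a minimal stratum lying over $W$. Let $\overline W$ be its image.

Suppose that a minimal stratum $W_2$ has image $\overline W_2\ne\overline W$. Images of minimal strata are minimal lc centers \cite[Section 4.4]{K}, so $\overline W\cap\overline W_2=\emptyset$. On a log resolution $p\colon\widetilde\cX\to\overline\cX$, write $K_{\widetilde\cX}+\widetilde D\sim F$, where $\widetilde D$ is the sum of the lc places and $F\ge0$ is exceptional. Let $S\le\widetilde D$ be the sum of the components that map into $\overline W\cup\overline W_2$. After blowing up strata, no stratum of $\widetilde D-S$ maps into this set. Put $G=F+\lceil p^*\overline L\rceil$. Then $H^0(G)=\fa$ and
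\[
G-S\sim K_{\widetilde\cX}+(\widetilde D-S)+\{-p^*\overline L\}+p^*\overline L .
\]
By the torsion-freeness and vanishing theorems \cite[Theorem 6.3]{F}, the map $p_*\cO(G)\to p_*\cO_S(G)$ is surjective and $H^1(p_*\cO(G-S))=0$. So $\fa\to H^0(S,G|_S)$ is surjective.

Thus every element of $\fa$ can be changed so that it vanishes on $\overline W_2$, without changing it on $\overline W$. For a rational interior point $v_2$ of the simplex of $W_2$, the module $\{\theta\in\fa\mid v_2(\theta)>v_2(\fa)\}$ is then admissible. This contradicts minimality.

So all minimal strata have image $\overline W$. The chains exist by Koll\'ar's theorem on $\mathbb P^1$-links \cite[Theorem 4.40]{K}. Let $V$ be a $(w+1)$-dimensional stratum with image $\overline W$. If one component of $\partial V$ is birational to $\overline W$, then the generic fiber of $(V,\partial V)$ is $\mathbb P^1$ with two rational points. The remaining assertions follow by induction along the chains.
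\end{proof}

\subsection{The minimal strata}

A minimal stratum $W$ is canonical with $K_W\sim0$. Hence $A_W=\Aut^0W$ is an abelian variety isogenous to $\Alb W$ \cite{Ka}. It acts on every canonical birational model of $W$ with trivial canonical class. Put $\fg_W=\Lie A_W=\Lie\Alb W$. It contains the lattice $\Lambda_W=H_1(W,\Z)/\text{torsion}$.

Pulling back a divisor $F$ by a general orbit map $A_W\to W_{\rm reg}$ gives a Hermitian form $\fo F$ on $\fg_W$. This form is semipositive if $F$ is effective, and positive definite if $F$ is big. Hermitian forms are linear in the first variable, and we write $h(y)=h(y,y)$.

For an elliptic curve $E\subset A_W$, a \emph{unit vector} is a vector $e\in\Lie E$ of norm one for the principal polarization. If $F$ is an integral Weil divisor, then
\begin{equation}\label{integral}
y\longmapsto\fo F(y,e)\,e\quad\text{maps $\Lambda_W$ into $\Lambda_W\cap\Lie E$.}
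\end{equation}
Indeed, up to sign, this map is induced by the rational map $W\dashrightarrow\Pic E$ that restricts $F$ to the $E$-orbits.

We call a stratum $V$ of dimension $w+1$ an \emph{edge}. The pair $(V,\partial V)$ is plt, and the normal sheaf of $\partial V$ is integral because the different is zero. A $\Q$-Cartier divisor $F$ on $V$ gives a form $\fo F$ on $\bigoplus_{W\subset\partial V}\fg_W$.

\begin{lem}\label{edge}
Let $L$ be semi-ample and big on an edge $V$. Put $h=\fo L$ and $\nu=\fo{\partial V}$. There is $\ell>0$ such that one of the following holds.

\textup{(I)} $\partial V=W$ is irreducible. There is a projection $P$ of $\fg_W$, with the same kernel as $\fg_W\to\Lie\Alb V$, such that $9!\,P$ preserves $\Lambda_W$ and
\[
\ell\nu\le h-P^*h .
\]
If $Py=y$ and $\nu(y)=0$, then $\fo F(\cdot,y)$ is $P$-invariant for every $F$.

\textup{(II)} $\partial V$ has a birational involution $s$ with irreducible quotient, and $\Alb V=\Alb(\partial V/s)$. We have
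\[
\ell\nu\le\tfrac12(h-s^*h)+\rho\,|e^*|^2 .
\]
The last term is absent, except in a case that we call \emph{ramified}. In that case $\partial V=W$ is irreducible, $1-s=2e^*(\cdot)\,e$ for a unit vector $e$ of an elliptic curve in $A_W$, and $\rho=\min\{h(e),8\ell\}$.

If $sy=y$ and $\nu(y)=0$, then $\nu(\cdot,y)$ is anti-invariant under $s$. Moreover, for every $F$ there is $\lambda$ such that $(\fo F-\lambda\nu)(\cdot,y)$ is $s$-invariant. For $F=L$ we can take $\lambda=\ell$.
\end{lem}

\begin{proof}
\setcounter{step}{0}
\begin{step}
We pass to a Mori fiber space. Take a small $\Q$-factorialization. Run a $K_V$-MMP over the ample model of $L$, and continue with scaling of $L$. Since $K_V\sim-\partial V$, we reach a Mori fiber space $f\colon V'\to T$ with $L'-\ell\,\partial V'\sim_{\Q,T}0$. Here $\ell$ is the pseudo-effective threshold of $L-\ell\,\partial V$.

The components of $\partial V$ are disjoint, and $\partial V$ is positive on each contracted ray. So no component is contracted, and $(V',\partial V')$ is plt. Also $\Alb V=\Alb T$. We mark the forms computed on $V'$ with a prime. The negativity lemma gives
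\[
h\le h',\qquad \nu\le\nu',\qquad h-\ell\nu\ge h_T:=h'-\ell\nu' ,
\]
and $h_T$ is pulled back from $T$.

The MMP is also $(K_V\pm\varepsilon F)$-negative for small $\varepsilon$. Hence $\pm\varepsilon(\fo F-\fo{F'})\le\nu'-\nu$, and so
\begin{equation}\label{equal}
\nu(y)=\nu'(y)\ \Longrightarrow\ \fo F(\cdot,y)=\fo{F'}(\cdot,y)\ \text{ for all }F .
\end{equation}
Finally, $F'-\lambda\,\partial V'$ is pulled back from $T$ for some $\lambda$.
\end{step}

\begin{step}
We prove (I) when the general fiber $V_t$ has dimension at least two. The ample divisor $W_t=\partial V'|_{V_t}$ is connected. So $W'=\partial V'$ is irreducible, $W'\to T$ is a contraction, and $A_W$ acts on $T$. The identity component $E$ of $\ker(A_W\to\Alb T)$ acts trivially on $T$.

If $\dim V_t\ge3$, then $q(W_t)=0$ by Kawamata--Viehweg vanishing, so $E=0$. If $\dim V_t=2$, then $V_t$ is a Du Val del Pezzo surface and $W_t$ is a genus one curve. Therefore either $E=0$, or $W_t\cong E$ and $1\le\nu'(e)\le9$ for a unit vector $e$. Let $P$ be the $\nu'$-orthogonal projection with kernel $\Lie E$. By (\ref{integral}), $9!\,P$ is integral. Its image is $\Lie A_1$ for an abelian subvariety $A_1$.

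The pullback of $W'|_{W'}$ to $W_t\times A_1$ has no mixed term. This is clear if $q(W_t)=0$, and it holds by orthogonality if $E\ne0$. In the remaining case, a nonzero homomorphism $A_1\to\Pic^0W_t$ would make the local system $H^1(W_t,\Q)$ constant. That would give $q(W)>q(T)$, contrary to $E=0$.

We claim that $P^*\nu'\le0$. Otherwise there is a smooth projective curve $C\to A_1$ of positive $\nu'$-degree. Let $S$ be a general fiber of the map $V'\times C\to T$ given by $(x,c)\mapsto c^{-1}f(x)$. Then $S$ is normal, and $S\to C$ has klt general fiber. The divisor $-K_{S/C}\sim W'|_S$ is supported on $W_t\times C$ and is ample there. So it is nef and big, contrary to (K7).

As $h_T$ kills $\Lie E$, we get $P^*h\le P^*h'\le h_T\le h-\ell\nu$. If $Py=y$ and $\nu(y)=0$, then $\nu'(y)=0$ as well. By (\ref{equal}), $\fo F(z,y)=\lambda\nu'(z,y)=0$ for $z\in\Lie E$.
\end{step}

\begin{step}
We prove (II) when $V_t=\mathbb P^1$. The Stein factorization of $\partial V'\to T$ is a double cover of $T$. Let $s$ be its involution and $R$ its ramification divisor. Then $R$ is equivalent to the pullback of $-K_T$.

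Let $C\to A_W$ be any smooth projective curve, and map it to $\partial V'$ by a general orbit map. Let $S$ be the normalization of $V'\times_TC$. The pullback of $\partial V'$ to $S$ is a sum of two sections $C_1+C_2$. If $\Delta_S\ge0$ is the conductor, then $K_{S/C}+\Delta_S+C_1+C_2$ is the pullback of $-K_T$. Adjunction on $C_1$ gives $C_1\cdot C_2\le R\cdot C$. The Hodge index theorem gives $(C_1+C_2)^2\le4\,C_1\cdot C_2$. Since $C$ is arbitrary,
\begin{equation}\label{conic}
\nu'+s^*\nu'\le4\fo R .
\end{equation}
Therefore $s^*h\le h_T+\ell s^*\nu'\le h-2\ell\nu+4\ell\fo R$, that is,
\[
\ell\nu\le\tfrac12(h-s^*h)+2\ell\fo R .
\]

The vector fields fixed by $s$ preserve $R$, so they lie in the kernel of $\fo R$. Suppose that $\fo R\ne0$; this is the ramified case. Along $R$, the anti-invariant vector fields lie in the $(-1)$-eigenline of $s$, and nonzero fields in $\fg_W$ have no zeros. So the anti-invariant fields form the Lie algebra of an elliptic curve $E$. A general $E$-orbit meets $R$ transversally in the four fixed points of $s$ on that orbit. Thus $\fo R=4|e^*|^2$, which gives the inequality with $8\ell$ in place of $\rho$.

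Put $P_0=\frac12(1+s)$. By (\ref{conic}), $P_0^*\nu'\le0$. Since $h_T$ is invariant and semipositive, $P_0^*h\le P_0^*h_T\le h_T\le h-\ell\nu$. As $h-P_0^*h=\frac12(h-s^*h)+h(e)|e^*|^2$, the inequality also holds with $h(e)$ in place of $\rho$.

Finally, (\ref{conic}) gives $\nu\le\nu'\le2\fo R+\frac12(\nu'-s^*\nu')$, whether or not $V$ is ramified. If $sy=y$ and $\nu(y)=0$, these three forms all vanish at $y$. So they have the same pairing with $y$, and for the third form this pairing is anti-invariant. The last assertion follows from (\ref{equal}).\qedhere
\end{step}
\end{proof}

The next lemma turns such inequalities into a bound on an index.

\begin{lem}\label{lattice}
Let $\Lambda$ be a lattice of full rank in a Euclidean space of dimension $b$. Let $\nabla_j$ be finitely many endomorphisms of $\Lambda$, and let $c_j$ and $C$ be positive numbers. If
\[
\sum c_j|\nabla_jy|^2<C\sum c_j(\nabla_jy,y)\qquad\text{for all }y\ne0,
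\]
then $\sum\nabla_j\Lambda$ has index at most $b!\,C^b$ in $\Lambda$.
\end{lem}

\begin{proof}
We may assume that $\sum c_j=1$. Put $M=\sum c_j\nabla_j$. Its symmetric part $S$ is positive definite, so $\det M\ge\det S>0$. In particular the index $I$ is finite.

Choose $j_1,\dots,j_b$ independently at random, with probabilities $c_j$. Let $\delta$ be the coefficient of $x_1\cdots x_b$ in $\det(\sum_ix_i\nabla_{j_i})$. Then $\delta\in I\Z$ and $\mathbb E\,\delta=b!\det M$.

Let $u_1,\dots,u_b$ be an orthonormal eigenbasis of $S$. Then $\delta$ is the sum over permutations $\sigma$ of $\det(\nabla_{j_{\sigma(1)}}u_1,\dots,\nabla_{j_{\sigma(b)}}u_b)$. By the Cauchy--Schwarz and Hadamard inequalities,
\[
I\,b!\det M\le I\,\mathbb E|\delta|\le\mathbb E\,\delta^2\le b!^2\prod_i\sum_jc_j|\nabla_ju_i|^2\le b!^2C^b\det S .\qedhere
\]
\end{proof}

\begin{prop}\label{minimal}
Let $\cX$ be as in Lemma \ref{onecenter}, and let $\tau$ be a character of $H_1(D,\Z)$. Then a bounded multiple of $\tau$ is trivial on every minimal stratum.
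\end{prop}

\begin{proof}
\setcounter{step}{0}
By Proposition \ref{torsion}, we may assume that on every stratum $V$ the character $\tau$ factors through $H_1(\Alb V,\Z)$. Use $\phi$ to identify all the pairs $(\fg_W,\Lambda_W)$ with one pair $(\fg,\Lambda)$. Then $L$ gives a single positive definite form $h$ on $\fg$. By the chains in Lemma \ref{onecenter}, $\tau$ gives a single character of $\Lambda$. We must bound its order.

\begin{step}
We add up the inequalities of Lemma \ref{edge}. A \emph{flag} is a pair $j=(W\subset V)$ of a minimal stratum and an edge. Let $\nu_j$ be the form on $\fg$ defined by the normal sheaf of $W$ in $V$, and put $m_j=\prod_{D_f\supset V}a_f^{-1}$. Since $X_0|_W\sim0$, the sum of $m_j\nu_j$ over the flags at any $W$ is zero. Hence
\begin{equation}\label{sumzero}
\sum_jm_j\nu_j=0 .
\end{equation}

If $\phi$ contracts $V$, apply Lemma \ref{edge} with any ample divisor. Then $s$ induces the identity of $\fg$, so the two flags of $V$ satisfy $\nu_j+\nu_{j'}\le0$.

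If $\phi$ does not contract $V$, apply Lemma \ref{edge} with $L$. For each flag $j$ of $V$ we get a number $\ell_j$ and an endomorphism $g_j$ of $\fg$, induced by $P$ or $s$. Put $c_j=m_j/\ell_j$ in case (I) and $c_j=m_j/(2\ell_j)$ in case (II). If $V$ has two flags, their maps are mutually inverse and their weights $c_j$ are equal.

From now on, sums run over the flags of uncontracted edges. For a Hermitian form $\eta$ on $\fg$, put
\[
\Phi(\eta)=\sum c_j(\eta-g_j^*\eta)+\sum_{j\text{ ramified}}2c_j\rho_j|e_j^*|^2 .
\]
By (\ref{sumzero}), $\Phi(h)\ge0$.

Put $\nabla_j=1-g_j$ and $\fg_0=\bigcap\ker\nabla_j$. Let $\mathcal F$ be the compact convex set of forms $\eta$ satisfying
\[
0\le\eta\le h,\qquad\eta|_{\fg_0}=h|_{\fg_0},\qquad\Phi(\eta)\ge0,\qquad\eta(e_j)\ge\rho_j\ \text{ for ramified }j .
\]
It contains $h$. For $\eta\in\mathcal F$ and $y\in\fg_0$, we have $\eta(\cdot,y)=h(\cdot,y)$. For $\eta\in\mathcal F$ and any $y$, we have
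\[
(\eta-g_j^*\eta)(y)=2\re\eta(\nabla_jy,y)-\eta(\nabla_jy),
\]
and also $2\rho_j|e_j^*(y)|^2\le\frac12\eta(\nabla_jy)$ if $j$ is ramified. Therefore
\begin{equation}\label{dirichlet}
\sum c_j\,\eta(\nabla_jy)\le4\sum c_j\re\eta(\nabla_jy,y) .
\end{equation}

Fix a minimal element $\eta$ of $\mathcal F$. By (\ref{dirichlet}), its kernel $\mathfrak k$ is stable under all the $g_j$. Call a ramified flag \emph{tight} if $\eta(e_j)=\rho_j$, and put
\[
\fg_1=\{y\in\fg_0\mid\nu_j(y,e_j)=0\text{ for all tight }j\}.
\]
\end{step}

\begin{step}
We show that $\fg_1=0$. Let $y\in\fg_0$. Each edge contributes a nonpositive number to the value of (\ref{sumzero}) at $y$, so each contributes zero. Thus the equality statements of Lemma \ref{edge} apply to $y$ on every edge.

For a minimal stratum $W$, let $U_W\subset\fg^*$ be the span of the covectors $\fo{F|_W}(\cdot,y)$, where $y\in\fg_1$ and $F$ is a divisor on $\cX$. It contains $\nu_j(\cdot,y)$ for the flags at $W$. In case (II), $s^*$ sends $\fo F(\cdot,y)$ to $(\fo F-2\lambda\nu)(\cdot,y)$. Applied to the contracted edges, this shows that $U=U_W$ does not depend on $W$. On the other edges, the equality statements show the following.
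\begin{itemize}
\item $U$ is stable under all the $g_j^*$.
\item In case (I), $g_j^*$ is the identity on $U$.
\item $U$ kills $e_j$ for every tight $j$.
\end{itemize}

Let $U'\subset U$ be the subspace of covectors that kill $\fg_0+\mathfrak k$. It is stable under the $g_j^*$. Suppose that $U'\ne0$. The operator $\sum c_jg_j^*$ preserves the cone generated by the forms $|\alpha|^2$ with $\alpha\in U'$. On $U'$, each $g_j^*$ has square $1$ or belongs to a mutually inverse pair with equal weights. By Minkowski's determinant inequality and the inequality $x+x^{-1}\ge2$, the operator multiplies $\det^{1/\dim U'}$ by at least $\sum c_j$. So its spectral radius is at least $\sum c_j$.

By the Perron--Frobenius theorem, there is $\Psi\ne0$ in the cone with $\sum c_j(g_j^*\Psi-\Psi)\ge0$. This form kills $\fg_0$, $\mathfrak k$ and the tight $e_j$. Hence $\eta-\varepsilon\Psi\in\mathcal F$ for small $\varepsilon>0$, contrary to minimality. So $U'=0$.

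Now let $y\in\fg_1$, and put $\alpha=h(\cdot,y)=\eta(\cdot,y)$. Then $\alpha$ lies in $U$ and kills $\mathfrak k$. So $g_j^*\alpha-\alpha\in U'=0$ for every $j$. This means that $\alpha$ descends compatibly to $\Alb V$ for every edge $V$. By Lemma \ref{cohom}(2), $\alpha=0$, and hence $y=0$.
\end{step}

\begin{step}
We apply Lemma \ref{lattice}. Put $\eta'=(1-\varepsilon)\eta+\varepsilon h\in\mathcal F$. For small $\varepsilon>0$, this form is positive definite and $\eta'(e_j)\le9\ell_j$ for every tight $j$. For tight $j$, put $\nabla_j'y=\nu_j(y,e_j)e_j$. For an endomorphism $\nabla$ of $\fg$, put
\[
Q_\nabla(y)=10\re\eta'(\nabla y,y)-\eta'(\nabla y).
\]
By (\ref{dirichlet}), $\sum c_jQ_{\nabla_j}$ is semipositive and vanishes exactly on $\fg_0$.

For $y\in\fg_0$ and tight $j$, Lemma \ref{edge} gives $\eta'(e_j,y)=h(e_j,y)=\ell_j\nu_j(e_j,y)$. Thus $Q_{\nabla_j'}(y)\ge\ell_j|\nu_j(y,e_j)|^2$. Since $\fg_1=0$, the form $\sum Q_{\nabla_j'}$ is positive definite on $\fg_0$. Hence $\sum c_jQ_{\nabla_j}+\delta\sum Q_{\nabla_j'}$ is positive definite on $\fg$ for small $\delta>0$.

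By Lemma \ref{edge} and (\ref{integral}), the maps $9!\,\nabla_j$ and $9!\,\nabla'_j$ preserve $\Lambda$. Their images are killed by $\tau$, because $\tau$ factors through the Albanese variety of each edge. By Lemma \ref{lattice} with $C=10\cdot9!$, the order of $\tau|_\Lambda$ is bounded.\qedhere
\end{step}
\end{proof}

\subsection{Maximal degenerations}

In this subsection $k=n$. We consider only models for which $\Sigma$ is a simplicial complex; they exist by subdivision. By \cite{KX}, the strata are rationally connected and $\Sigma$ is a pseudomanifold. Since $K_V+\partial V\sim0$ for every stratum $V$, every link in $\Sigma$ has the rational homology of a sphere. By Lemma \ref{cohom}, so does $\Sigma$.

The pair $(\cX,D)$ is snc along its one-dimensional strata (cf.~\cite{NXY}). Indeed, pass to the local cover on which the $n$ components through such a stratum are Cartier. This presents the pair as a diagonal quotient of an snc pair, by a group acting faithfully on the stratum. The group is trivial because $K_\cX+D$ is Cartier.

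Let $v_f$ be the generator of the cone over $\Sigma$ that corresponds to $D_f$. Each $(n-1)$-simplex $\rho$ corresponds to a curve $C_\rho\cong\mathbb P^1$. The relation
\begin{equation}\label{affine}
\sum_f(D_f\cdot C_\rho)\,v_f=0
\end{equation}
identifies the linear spans of the two maximal cones adjacent to $\rho$.

A \emph{parallel field} is a choice of a real vector $\xi=\sum\xi_fv_f$ for each maximal cone, with $\sum a_f\xi_f=0$, compatible with these identifications. Let $\Xi(\cX)$ be the space of parallel fields. It does not change under subdivision.

Let $L$ be a divisor and $\xi$ a parallel field. To a crossing of $\rho$ into the simplex with new vertex $f$, assign the number $(L\cdot C_\rho)\,\xi_f$. It changes sign when the crossing is reversed. Its sum along a loop is called the \emph{flux} of $L$. The flux is invariant under subdivision, since each term is a jump of the $\xi$-derivative of a local piecewise linear function of $L$.

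The next lemma is modelled on the device of moving the singularities of an affine surface, which is due to Kontsevich--Soibelman and is used in \cite{GHK}.

\begin{lem}\label{noparallel}
There is a model with $\Xi(\cX)=0$.
\end{lem}

\begin{proof}
\setcounter{step}{0}
Choose $\cX$ with $\dim\Xi(\cX)$ minimal. Let $L$ be very ample and let $\xi\in\Xi(\cX)$. We claim that the flux of $L$ around every $(n-2)$-simplex is zero.

Grant this. Since $\Sigma$ is oriented and $H_{n-1}(\Sigma,\Q)=0$, the numbers assigned to crossings are the increments of a function on the set of $n$-simplices. On a simplex where this function is largest, all the $\xi_f$ are nonnegative. As $\sum a_f\xi_f=0$, we get $\xi=0$ on that simplex, and hence everywhere.

To prove the claim, fix an $(n-2)$-simplex $\sigma$, and let $S$ be the corresponding surface.

\begin{step}
We give a criterion for zero flux, valid on any model. The flux around $\sigma$ is $L\cdot Z$, where $Z=\sum\xi_{f(\rho)}C_\rho$ is supported on the cycle $\partial S$, and $f(\rho)$ is the new vertex at the crossing of $\rho$. By (\ref{affine}), $Z$ is orthogonal to every component of $\partial S$. Suppose that some proper part of $\partial S$ supports a nonzero effective divisor of square zero. Then $\partial S$ supports a divisor of positive square. By the Hodge index theorem $Z\equiv0$, so the flux is zero.
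\end{step}

\begin{step}
We construct another model. Let $\ell$ be the pseudo-effective threshold of $L|_S-\ell\,\partial S$. By the MMP for surfaces, $\ell$ is rational and this divisor is $\Q$-linearly equivalent to an effective divisor $G$. The positive part of $G$ is zero or a multiple of a fiber of a fibration. In the second case we take the fiber through a node of $\partial S$. A nonconstant function with poles only along $G$ then has a pole along an lc place of $(S,\partial S)$.

After replacing $L$ with a multiple, Serre vanishing gives a section $\theta$ of $L$ that vanishes on all one-dimensional strata, and whose divisor on $S$ is a multiple of $\ell\,\partial S+G$. Then $v(\theta)$ is zero on $\sigma$ and positive outside the $(n-2)$-skeleton. Near a general point of $\sigma$, the function $v(\theta)$ is determined by $\theta|_S$. So there it is linear outside finitely many half-hyperplanes bounded by $\sigma$. We count the $(n-1)$-simplices containing $\sigma$ among these half-hyperplanes.

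Fix a small disc transverse to $\sigma$ at such a point. Take $M$ so large that the set $\Omega=\{v\mid v(\theta)>1/M\}$ contains the boundary of the disc and meets every $(n-1)$-simplex. Put
\[
\fa=\cO\,\theta^M+t\,H^0(\cX,ML).
\]
Apply Lemma \ref{flop} on a subdivision $\cX'$ where both $v(\theta)$ and $v(\fa)=\min\{Mv(\theta),1\}$ are linear. The horizontal part $\Theta$ of $\operatorname{div}\theta$ on $\cX'$ contains no stratum. The base locus is the intersection of $\Theta$ with the components of $D$ on which $v(\fa)<1$.

Hence the flops do not touch the curves $C_\rho$ for which $\rho$ meets $\Omega$. The set $\Omega$ meets each old simplex in a convex set. So restriction to $\Omega$ gives an injection $\Xi(\cX^+)\to\Xi(\cX)$, which is bijective by minimality. Thus $\xi$ extends from $\Omega$ to a parallel field for $\cX^+$.
\end{step}

\begin{step}
We compute the flux on $\cX^+$. The flux of $L^+$ along the boundary of the disc is $M$ times the flux of $L$ around $\sigma$. After a small perturbation of the disc, it is also the sum of the fluxes of $L^+$ around the $(n-2)$-simplices $\sigma'$ of $\cX^+$ that the disc crosses. We show that each of these is zero. Let $S'\subset\cX'$ be the surface corresponding to $\sigma'$.

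Suppose that $\sigma'\subset\sigma$. Then $S'$ is birational to $S$, and $L'|_{S'}\sim M\Theta|_{S'}$. This divisor has Iitaka dimension zero, by the choice of $G$ and because $\Theta$ contains no stratum. So the semi-ample divisor $L^+$ is trivial on the transform of $S'$, and its flux is zero.

Suppose that $\sigma'\not\subset\sigma$. Then the affine structure of $\cX'$ is nonsingular along the interior of $\sigma'$. So $\partial S'$ has the intersection matrix of a toric surface, whose rays are the simplices $\rho\supset\sigma'$. The curve $C_\rho$ is disjoint from $\Theta$ unless $\rho$ lies in one of the half-hyperplanes of Step 2. If no ray does, then $\partial S'$ is untouched by the flops, and it supports a divisor of positive square. Otherwise exactly two rays do, and they are opposite. The rays strictly on one side of them form a fiber of a toric ruling. This is an effective divisor of square zero that the flops do not touch. In both cases the flux is zero by Step 1.\qedhere
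\end{step}
\end{proof}

We use the mirror construction in the following form. Curve classes are specialized to powers of one variable $u$ by means of an ample divisor.

\begin{thm}[Gross--Siebert {\cite[Assumptions 1.1, Sections 3, 5, 6]{GS2}}; see also \cite{GS1,GHS}]\label{mirror}
Let $(Y,\sum D_i)$ be a projective snc pair with connected intersections of components, such that $K_Y+\sum D_i\sim_\Q\sum b_iD_i$ with $b_i\ge0$. Call a stratum \emph{good} if $b_i=0$ for all $D_i$ containing it. Assume that
\begin{itemize}
\item there is a good stratum of dimension zero,
\item good one-dimensional strata meet only good components, and
\item in each good stratum of dimension at least two, including $Y$, the union of the smaller good strata is connected.
\end{itemize}
Then the Stanley--Reisner ring $R_0$ of the complex of good strata has a flat formal deformation over $\C[[u]]$. It has a basis $\vartheta_p$ lifting the monomials $x^p$, with the following properties.
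\begin{enumerate}
\item If $\vartheta_r$ occurs in $\vartheta_p\vartheta_q$, then some curve class $\beta$ satisfies $\beta\cdot D_i=p_i+q_i-r_i$ for all $i$.
\item Outside the strata of codimension two, the deformation is covered by charts
\[
x_fx_{f'}\prod_{i\in\rho}x_i^{D_i\cdot C_\rho}=u^\kappa\varphi,\qquad\kappa>0,\quad\varphi\equiv1\bmod u .
\]
Here $f$ and $f'$ are the vertices opposite to $\rho$, and the $x_i$ with $i\in\rho$ are invertible. The transition maps multiply the coordinates by units congruent to $1$ modulo $u$.
\end{enumerate}
\end{thm}

\begin{prop}\label{maximal}
If $\Xi(\cX)=0$, then $H_1(\Sigma,\Z)$ has bounded exponent.
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
We construct the mirror. Extend $\cX$ over a projective curve. Take a log resolution $Y$ which, near $X_0$, is an isomorphism over the snc locus. As boundary, take the special fiber, the exceptional divisors, and a nonempty finite set of other fibers. Choose this set so that the log canonical divisor is supported on the boundary. Then add the fibers over a general divisor linearly equivalent to a large multiple of that set.

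The log canonical divisor is now $\Q$-linearly equivalent to an effective combination of boundary components, with coefficient zero exactly on the $D_f$. So Theorem \ref{mirror} applies, and the complex of good strata is $\Sigma$.

The class $\beta$ in (1) has degree zero on the other fibers, hence on $X_0$. So the deformation is graded by $\deg x_f=a_f$. The sum of its graded pieces is a finitely generated flat $\C[[u]]$-algebra $R$.
\end{step}

\begin{step}
We show that the geometric generic fiber $\check X$ of $\operatorname{Proj}R$ is normal and of Calabi--Yau type. The complex $\Sigma$ and its links are rational homology spheres. So $R_0$ is Gorenstein, with $\omega_{R_0}\cong R_0$ as a graded module \cite[Chapter II]{S}. It is also slc.

These properties pass to the geometric generic fiber of $\operatorname{Spec}R$. By (2), that fiber is regular in codimension one. So it is a normal lc cone whose canonical module is generated in degree zero. Hence $\check X$, with the orbifold boundary of the cone, is an lc log Calabi--Yau pair.
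\end{step}

\begin{step}
We show that $q(\check X)=0$. Otherwise, a resolution of the generic fiber has a nonzero $1$-form. Pull it back to the cone. On the open set in (2), the relative logarithmic $1$-forms are locally free. So after we multiply the form by a power of $u$, it reduces to a nonzero logarithmic form on the special fiber.

This form has degree zero and is killed by the Euler field. On each component it is therefore $\sum\xi_f\,d\log x_f$, with constant coefficients satisfying $\sum a_f\xi_f=0$. Logarithmic differentiation of the equation in (2) gives the relation (\ref{affine}) modulo $u$. So the real and imaginary parts of $\xi$ are parallel fields. This contradicts $\Xi(\cX)=0$.
\end{step}

By Proposition \ref{torsion}, the first homology group of a resolution of $\check X$ has bounded exponent. A connected cyclic cover of $\Sigma$ of degree $r$ gives a connected cyclic \'etale cover of $\operatorname{Proj}R_0$. This cover lifts to $\operatorname{Proj}R$. Its special fiber is connected and reduced, so its geometric generic fiber is connected. Since $\check X$ is normal, the cover remains connected over a resolution. Hence $r$ is bounded.
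\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{CY}]
If $k<n$, take the model of Lemma \ref{onecenter}. If $k=n$, take the model of Lemma \ref{noparallel}. Put $\iota=\ind X$. On a log resolution, all multiplicities of the special fiber are divisible by $\iota$. So adjoining $t^{1/\iota}$ gives a cyclic \'etale cover of the resolution, and hence of the klt variety $\cX$. The special fiber of the cover is connected. It therefore defines a character $\tau$ of $H_1(D,\Z)$ of order $\iota$.

A bounded multiple of $\tau$ is trivial on the minimal strata. This is Proposition \ref{minimal} if $k<n$, and it is clear if $k=n$. We extend this to all strata $V$ by induction on $\dim V$.

Take a terminalization of a small $\Q$-factorialization of $V$, and run an MMP to a Mori fiber space $V'\to T$. Some component $S$ of the crepant boundary, which is reduced, dominates $T$. The general fiber is a terminal Fano variety, so it lies in a bounded family \cite{B1}. Hence the general fiber of $S\to T$ has boundedly many components. Thus $\pi_1$ of a resolution of $S$ has image of bounded index in $\pi_1(T)=\pi_1(V)$. The center of $S$ on $V$ is a smaller stratum, which completes the induction.

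So a bounded multiple $\tau'$ of $\tau$ is trivial on every stratum. Let $r$ be its order. The corresponding cover of $\cX$ is a model of $X_{\K_r}$, possibly not $\Q$-factorial. Its dual complex $\Sigma'$ is a connected cyclic cover of $\Sigma$ of degree $r$.

If $k<n$, then $\Sigma$ and $\Sigma'$ both have Euler characteristic $1$ by Lemma \ref{cohom}, so $r=1$. If $k=n$, then $r$ is bounded by Proposition \ref{maximal}. In both cases $\iota$ is bounded.
\end{proof}

\end{document}
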